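\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Eis}{Eis}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fI}{\mathfrak I}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

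\title{Outer automorphisms and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homomorphism $\Out(F_n)\to GL(n,\ZZ)$ is known to kill stable rational cohomology. We show that it kills all rational cohomology in positive degrees below $2n-5$, and that its rank in degree $2n-5$ is the dimension of the space of level one cusp forms of weight $n-1$. This gives an infinite family of nonzero classes of odd degree for $\Out(F_n)$. The proof also gives a sharp stable range, of slope two, for the rational cohomology of $GL(n,\ZZ)$.
\end{abstract}

\maketitle

\section*{introduction}

In this paper we find the degree in which the natural homomorphism
\[
\phi:\Out(F_n)\to GL(n,\ZZ)
\]
stops being rationally trivial. Let $\cS_k$ be the space of holomorphic cusp forms of weight $k$ for $SL(2,\ZZ)$.

\begin{thm}\label{thm:main}
Let $n\geq3$. The map
\[
\phi^\ast:H^q(GL(n,\ZZ);\QQ)\to H^q(\Out(F_n);\QQ)
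\]
is zero for $0<q<2n-5$. For $q=2n-5$ its rank is $\dim\cS_{n-1}$. The same statements hold for $\Aut(F_n)$.
\end{thm}

The virtual cohomological dimension of $\Out(F_n)$ is $2n-3$ \cite{CV}, so this determines the rank of $\phi^\ast$ in all but the top two degrees.

\begin{rem}\label{rem:IKW}
Igusa \cite{Igusa} proved that
\[
H^q(GL(\infty,\ZZ);\QQ)\to H^q(\Out(F_n);\QQ)
\]
is zero for all $n$ and all $q>0$. Igusa, Klein and Williams \cite[Theorem 0.1]{IKW} gave a second proof and noted the consequence that $\phi^\ast=0$ for $0<q<(n-1)/2$. We use their theorem. Later, Galatius \cite{Gal} showed that $\Out(F_n)$ has no stable rational cohomology in positive degrees, and Li and Sun \cite{LS} extended the stable range of $GL(n,\ZZ)$, and hence the vanishing of $\phi^\ast$, to $q\leq n-2$. (See also \cite{KMP1}.) All earlier ranges known to us have slope at most one in $n$.
\end{rem}

We prove Theorem \ref{thm:main} together with the following statement about $GL(n,\ZZ)$ alone.

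\begin{thm}\label{thm:stable}
Let $n\geq3$. The restriction map
\[
H^q(GL(\infty,\ZZ);\QQ)\to H^q(GL(n,\ZZ);\QQ)
\]
is an isomorphism for $q<2n-5$. For $q=2n-5$ it is injective and its cokernel has dimension $\dim\cS_{n-1}$.
\end{thm}

\begin{rem}
This fails for $SL(n,\ZZ)$, which can have unstable classes in degree $n-1$ \cite{GG}. Like Li and Sun, we estimate degrees in Franke's filtration. The gain comes from using full level and the elements of determinant $-1$. Franke's work has been combined with the Chenevier--Lannes classification before, by Grbac and Grobner \cite{GG} and by Deng \cite{Deng}, who used a count of the same kind near the virtual cohomological dimension of $SL(n,\ZZ)$.
\end{rem}

The dimension formula for $\cS_k$ gives the following.

\begin{cor}
For $n=13$ and all odd $n\geq17$ we have $H^{2n-5}(\Out(F_n);\QQ)\neq0$. The dimension of this group is at least $\lfloor (n-1)/12\rfloor-1$.
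\end{cor}

Classes of odd degree have been found by computer for $n=7,8,9$ \cite{Bar,GVW}. The Euler characteristic shows that many more exist but does not give their degrees \cite{BV}. Cycles were built from cusp forms in \cite{CKV,CHKV}; as far as we know, it is open whether those cycles are nonzero. In even degree, Kupers, Miller and Patzt \cite{KMP2} recently proved that the Morita classes in $H_{2n-4}(\Out(F_n);\QQ)$, $n$ even, are nonzero.

Here is an outline of the argument. A degree estimate shows that, through degree $2n-5$, there is at most one unstable class for each eigenform in $\cS_{n-1}$ and there are no others. We construct these classes as Eisenstein series and detect them on a group of block triangular matrices with diagonal $GL(2,\ZZ)\times GL(2,\ZZ)\times1$. It remains to lift the detecting cycles to $\Aut(F_n)$. This reduces to a problem about twisted $3$-cycles in rank four, which we solve with an amalgam built from the rose and the theta graph.

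The last section treats even $n$, where $\cS_{n-1}=0$, and completes the proof of the following.

\begin{cor}\label{cor:first}
For $n\geq16$ the least positive degree in which $\phi^\ast\neq0$ is $2n-5$ if $n$ is odd and $2n-4$ if $n$ is even.
\end{cor}

Homology and cohomology have rational coefficients unless others are shown. We extend scalars to $\CC$ when using automorphic forms.

\section{The Franke filtration}

This section collects the known results that we need. For a Harish-Chandra module $\tau$ of $GL(e,\RR)$ write
\[
\cH^q(\tau)=H^q(\mathfrak{sl}_e,O(e);\tau).
\]
Normalized parabolic induction is written $\tau_1\times\cdots\times\tau_r$. Let $\fa\cong\RR^{r-1}$ be the Lie algebra of the center of the Levi subgroup modulo scalars. An infinitesimal character of $GL(e,\RR)$ is an unordered $e$-tuple of numbers. A \emph{string} is a set $\{x,x+1,\ldots,y\}$. The trivial representation of $GL(n,\RR)$ has as its infinitesimal character the string $\rho$ of length $n$ centered at $0$.

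\begin{defn}
A \emph{datum} $t$ consists of a decomposition $n=n_1+\cdots+n_r$, everywhere unramified irreducible representations $\pi_i$ in the discrete spectrum of $GL(n_i,\QQ)\RR_{>0}\backslash GL(n_i,\mathbb A)$, and real numbers $\nu_1\geq\cdots\geq\nu_r$. We require that the infinitesimal characters of the $\pi_{i,\infty}|\det|^{\nu_i}$ partition $\rho$. The datum is \emph{trivial} if $r=1$ and $\pi_1=1$. We let $I(t)$ be the module induced from
\[
\pi_{1,\infty}|\det|^{\nu_1}\otimes\cdots\otimes\pi_{r,\infty}|\det|^{\nu_r}\otimes\CC[\fa],
\]
where $\fa$ acts on the polynomial functions $\CC[\fa]$ by translation.
\end{defn}

Let $\cA$ be the space of automorphic forms on $GL(n,\ZZ)\RR_{>0}\backslash GL(n,\RR)$ with generalized infinitesimal character $\rho$. It contains the constants $\CC$.

\begin{thm}[{Franke \cite[Theorems 14 and 18]{Fr}; see also \cite[\S3]{LS}}]\label{thm:Franke}
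Regarding cochains as differential forms gives an isomorphism $\cH^\ast(\cA)\cong H^\ast(GL(n,\ZZ);\CC)$. The module $\cA/\CC$ has a finite filtration with one quotient for each nontrivial datum $t$, taken up to reordering of the factors, and this quotient is a direct summand of $I(t)$.
\end{thm}

Let $D_k$, $k\geq2$, be the discrete series of $GL(2,\RR)/\RR_{>0}$ with $SO(2)$-weights $\pm k,\pm(k+2),\ldots$. The \emph{Speh representation} $J(k,d)$ of $GL(2d,\RR)$ is the Langlands quotient of $D_k|\det|^{(d-1)/2}\times\cdots\times D_k|\det|^{(1-d)/2}$. Its infinitesimal character consists of two strings of length $d$ centered at $\pm(k-1)/2$.

By M\oe glin and Waldspurger \cite{MW1}, the discrete spectrum of $GL(n_i)$ is multiplicity free. It consists of the representations $\sigma[d]$, where $n_i=pd$ and $\sigma$ is cuspidal on $GL(p)$. Here $\sigma[d]$ is the irreducible quotient of $\sigma|\det|^{(d-1)/2}\times\cdots\times\sigma|\det|^{(1-d)/2}$.

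\begin{lem}\label{lem:factors}
Suppose that $\sigma[d]$ occurs in a datum. If $p=1$ it is the trivial representation. If $p>1$ then $n\geq12$, and $\sigma[d]_\infty$ is induced from $\lfloor p/2\rfloor$ Speh representations $J(k_j,d)$ together with, when $p$ is odd, a character of $GL(d,\RR)$ of order at most two.
\end{lem}

\begin{proof}
An unramified idele class character of $\QQ$ which is trivial on $\RR_{>0}$ is trivial. This settles $p=1$ and shows that $\sigma$ always has trivial central character. The infinitesimal character of $\sigma_\infty$ consists of distinct real numbers with integral differences. Clozel's purity lemma \cite[Lemme 4.9]{Cl} then says that $\sigma_\infty$ is induced from $\lfloor p/2\rfloor$ discrete series $D_{k_j}$ and at most one character of order at most two. The description of $\sigma[d]_\infty$ follows, since unitary induction for $GL$ is irreducible \cite{Vo}.

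By \cite[Theorem F]{CL}, a level one algebraic cuspidal representation of $PGL(p)$, $p>1$, has motivic weight at least $11$. Here the motivic weight is $\max(k_j-1)$, which is at most the diameter $n-1$ of $\rho$.
\end{proof}

Next we recall the cohomology of an induced module. Let $E$ be an irreducible algebraic representation. Let $\tau_1,\ldots,\tau_r$ be irreducible representations whose infinitesimal characters $\Sigma_1,\ldots,\Sigma_r$ partition that of $E^\ast$, up to a common translation. An \emph{inversion} is a pair $x\in\Sigma_i$, $y\in\Sigma_j$ with $i<j$ and $x>y$. If there are $\ell$ inversions, then by \cite[III.3.3]{BW}
\begin{equation}\label{eq:induced}
\cH^{\ast+\ell}\big((\tau_1\times\cdots\times\tau_r)\otimes E\big)\cong
\bigotimes_i\cH^\ast(\tau_i\otimes E_i)\otimes H^\ast(\fa;\CC).
\end{equation}
Here $\bigotimes E_i$ is the constituent of the cohomology of the nilradical with coefficients in $E$ which has the matching infinitesimal character \cite{Ko}. When $E$ is trivial, its highest weight is minus the sum of the roots given by the inversions. So the coordinate of this weight indexed by $x$ has the parity of the number of inversions containing $x$. For $I(t)$ the same formula holds with the last factor replaced by $H^\ast(\fa;\CC[\fa])=\CC$; see \cite[\S7.4]{Fr}.

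Finally, we need two standard computations.
\begin{enumerate}
\item[(a)] For $GL(e,\RR)$, the algebra $\cH^\ast(\CC)$ is exterior on the Borel classes of degrees $5,9,13,\ldots$ not exceeding $2e-1$. The group $\cH^\ast(\det)$ is zero if $e$ is odd and consists of the multiples of the Euler class if $e$ is even. In particular $\cH^q(\det)=0$ for $q<e$. (These are the two eigenspaces of a reflection in $H^\ast(SU(e)/SO(e))$.)
\item[(b)] We have $\cH^q(J(k,d)\otimes E)=0$ for $q<d(d+1)/2$. If $E^\ast$ and $J(k,2)$ have the same infinitesimal character on $\mathfrak{sl}_4$, then $\cH^3(J(k,2)\otimes E)$ is one-dimensional \cite{Sp,VZ}.
\end{enumerate}

\section{The degree estimate}

A normalized eigenform $f\in\cS_{n-1}$ generates a cuspidal representation $\sigma_f$ of $GL(2)$ with real component $D_{n-1}$. It gives a datum $t_f$ with
\[
n=4+(n-4),\qquad \pi_1=\sigma_f[2],\qquad\pi_2=1,\qquad\nu_1=\nu_2=0.
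\]

\begin{prop}\label{prop:degree}
Let $t$ be a nontrivial datum and suppose that $\cH^q(I(t))\neq0$ with $q\leq2n-5$. Then $q=2n-5$ and, up to order, $t=t_f$ for some $f$. Conversely, $\cH^{2n-5}(I(t_f))$ is one-dimensional.
\end{prop}

\begin{proof}
Lemma \ref{lem:factors} divides $\rho$ into \emph{double blocks}, which come from Speh representations, and \emph{single blocks}, which come from characters. Let their sizes be $2d_1,\ldots,2d_u$ and $e_1,\ldots,e_v$. A single block is a string. A block coming from $\pi_i$ is symmetric about $\nu_i$, so the blocks occur in order of weakly decreasing centers. Apply \eqref{eq:induced} to $I(t)$ and then to each $\pi_{i,\infty}$. By (b) we get
\begin{equation}\label{eq:first bound}
q\geq\ell+\sum d_i(d_i+1)/2,
\end{equation}
where $\ell$ counts the inversions between all the blocks. By (a) we also have a \emph{parity rule}: if a single block of size $e$ comes from a trivial $\pi_i$, and each of its elements lies in an odd number of inversions, then $e$ may be added to the right side of \eqref{eq:first bound}.

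Consider two blocks, the earlier with center $\nu$ and the later with center $\nu'$. For a pair $(x,y)$ from these blocks and its mirror image $(2\nu-x,2\nu'-y)$, the two differences are nonzero and have sum $2(\nu-\nu')\geq0$. So at least half of all pairs are inversions. If both blocks are single, all pairs are. With $\delta=\sum d_i$ this gives
\begin{equation}\label{eq:second bound}
q\geq h(\delta)+\sum_{i<j}d_id_j+\sum_{i<j}e_ie_j,\qquad
h(\delta)=\frac{\delta(\delta+1)}2+\delta(n-2\delta).
\end{equation}

Suppose that $\delta=0$. Then all $\pi_i$ are trivial and $v\geq2$. The last sum is at least $2n-4$ unless there are just two blocks, of sizes $1$ and $n-1$. In that case the parity rule gives $q\geq2n-2$. Hence $\delta>0$, and so $n\geq12$.

The function $h$ is concave, and both $h(3)=3n-12$ and $h(n/2)=n(n+2)/8$ are at least $2n-4$. Hence $\delta$ is $1$ or $2$. Since $h(1)=n-1$ and $h(2)=2n-5$, and since $v\geq2$ would make the last sum at least $n-2\delta-1$, we get $u=v=1$. The single block has size $n-2\delta>\delta$. By Lemma \ref{lem:factors} it therefore comes from a trivial $\pi_i$.

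Suppose that $\delta=1$. If the double block lies at one end of $\rho$, then $\ell=2n-4$. Otherwise it consists of the two endpoints of $\rho$, and the parity rule gives $q\geq(n-1)+(n-2)$. Both are impossible.

Thus $\delta=2$, $q=2n-5$, and exactly half of the pairs are inversions. So the double block has two elements on each side of the single block. It equals $\{\pm\frac{n-1}2,\pm\frac{n-3}2\}$, both centers are $0$, and the nontrivial factor is $\sigma[2]$ with $\sigma_\infty=D_{n-1}$. This says that $t=t_f$.

For $t_f$ we have $\ell=2n-8$, and each element of the single block lies in two inversions. By \eqref{eq:induced} and (b), $\cH^{2n-5}(I(t_f))=\cH^3(J(n-1,2)\otimes E_1)\otimes\cH^0(\CC)$ is one-dimensional.
\end{proof}

\begin{cor}\label{cor:upper}
For $n\geq3$ the map $H^q(GL(\infty,\ZZ))\to H^q(GL(n,\ZZ))$ is an isomorphism when $q<2n-5$. When $q=2n-5$ it is injective, with cokernel of dimension at most $\dim\cS_{n-1}$.
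\end{cor}

\begin{proof}
By Borel's theorem \cite{Bo}, the stable cohomology is the exterior algebra on all the Borel classes. So by (a), in these degrees the map is $\cH^q(\CC)\to\cH^q(\cA)$. By Theorem \ref{thm:Franke} and the proposition, $\cH^q(\cA/\CC)$ vanishes for $q<2n-5$ and has dimension at most $\dim\cS_{n-1}$ for $q=2n-5$. Now use the long exact sequence.
\end{proof}

\section{Eisenstein classes}

In this section and the next two, $n\geq13$ is odd. Put
\[
m=n-4,\qquad k=n-1=m+3,
\]
so that $2n-5=2m+3$. Let $F_n$ have basis $a_1,a_2,b_1,b_2,x_1,\ldots,x_m$, and let $\ZZ^n=A\oplus B\oplus X$ be the corresponding splitting of its abelianization. Set $M=A\oplus B$ and
\begin{align*}
N&=\Hom(B,A),& P&=(GL(A)\times GL(B))\ltimes N\subset GL(M),\\
U&=\Hom(X,M),& R&=P\ltimes U\subset GL(n,\ZZ).
\end{align*}

\begin{prop}\label{prop:detect}
The restriction map $H^{2n-5}(GL(n,\ZZ))\to H^{2n-5}(R)$ has rank at least $\dim\cS_k$.
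\end{prop}

We use the method of Harder and Schwermer, in which an Eisenstein class is detected by its constant term \cite{Sch}. Let $Q\subset Q'$ be the standard parabolic subgroups of types $(2,2,m)$ and $(4,m)$. Let $\cU$ be the unipotent radical of $Q$, with complexified Lie algebra $\fu$. The constant term $\varphi_Q$ of a function $\varphi$ is its average over $\cU(\ZZ)\backslash\cU(\RR)$.

Let $\fp\subset\Sym^2\CC^n$ be the space of traceless symmetric matrices. The circles $SO(2)\times SO(2)$ act on $A_\CC$ and $B_\CC$. Orient them so that the usual lift $\tilde g$ of $g\in\cS_k$ to $SL(2,\RR)$ has weight $k$, and choose vectors $a\in A_\CC$ and $b\in B_\CC$ of weight one. Define
\[
\xi=a^2\wedge b^2\wedge ab\wedge\bigwedge_{i=1}^m(ax_i\wedge bx_i)\in\Lambda^{2m+3}\fp.
\]

\begin{lem}\label{lem:weight}
The vector $\xi$ has weight $(k,k)$. Every vector in $\Lambda^{2m+3}\fp$ of weight $(k_1,k_2)$ with $k_1,k_2\geq k$ is a multiple of $\xi$.
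\end{lem}

\begin{proof}
The first statement is clear. The $2m+3$ factors of $\xi$ are a basis for the part of $\fp$ of positive total weight, and their total weights add up to $2k$. So a monomial of total weight at least $2k$ contains them all.
\end{proof}

For a cocycle $c\in\Hom_{O(n)}(\Lambda^{2m+3}\fp,\cA)$ and $g\in\cS_k$, put
\[
\lambda_g(c)=\int_{(SL(2,\ZZ)\backslash SL(2,\RR))^2}
c(\xi)_Q\big(\mathrm{diag}(h_1,h_2,1)\big)\,\overline{\tilde g(h_1)\tilde g(h_2)}\,dh_1\,dh_2.
\]

\begin{lem}\label{lem:period}
If the class of $c$ restricts to zero on $R$, then $\lambda_g(c)=0$.
\end{lem}

\begin{proof}
Write $v^\vee=(v,-)$ for the standard bilinear form on $\CC^n$, and let
\[
z=(a\otimes b^\vee)\wedge\bigwedge_{i=1}^m\big((a\otimes x_i^\vee)\wedge(b\otimes x_i^\vee)\big)\in\Lambda^{2m+1}\fu.
\]
The factors of $z$ commute since $(b,b)=0$. So $z$ is a Lie algebra cycle. It is a highest weight vector for the Borel subgroup of $SL(2,\CC)^2$ preserving $\CC a$ and $\CC b$. It therefore generates a space of cycles $Z\cong\Sym^{k-2}A_\CC\otimes\Sym^{k-2}B_\CC$.

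Let $\HH$ be the upper half plane. Pull the differential form $c$ back to $\cU(\RR)\times\HH^2$ by $(u,h)\mapsto uh$. This space is contractible, and the subgroup $SL(2,\ZZ)^2\ltimes\cU(\ZZ)$ of $R$ acts on it properly. So the pullback has an invariant primitive. Write forms in a left invariant coframe of $\cU(\RR)$, average their coefficients over $\cU(\ZZ)\backslash\cU(\RR)$, and evaluate on $Z$. This operation commutes with $d$ because $Z$ consists of cycles. It turns $c$ into an exact $2$-form $\eta$ of moderate growth on $(SL(2,\ZZ)\backslash\HH)^2$, with coefficients in $Z^\ast$. The projection of $a^2\wedge b^2\wedge z$ to $\Lambda^{2m+3}\fp$ is a nonzero multiple of $\xi$. So, up to a nonzero constant,
\[
\eta\big(h\cdot(a^2\wedge b^2)\big)(hz)=c(\xi)_Q(h)\qquad\text{for }h\in SL(2,\RR)^2.
\]

Let $\omega$ be the product of two copies of the antiholomorphic Eichler--Shimura form of $g$. This is a closed $2$-form of type $(0,2)$ with coefficients in $Z$. Suitably normalized, its value on $h\cdot(\bar a^2\wedge\bar b^2)$ is $\overline{\tilde g(h_1)\tilde g(h_2)}\,hz$. Thus $\lambda_g(c)$ is a constant multiple of $\int\eta\wedge\omega$.

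Near the cusp, the Eichler--Shimura form has a rapidly decreasing primitive. Hence $\omega=\omega_0+d\gamma$, where $\omega_0$ is closed with compact support and $\gamma$ is rapidly decreasing. By Stokes' theorem, $\int\eta\wedge\omega_0=0$ because $\eta$ is exact, and $\int\eta\wedge d\gamma=0$ because $\eta$ is closed and of moderate growth.
\end{proof}

\begin{lem}\label{lem:Eis}
For each normalized eigenform $f\in\cS_k$ there is a cocycle $c_f$ with $\lambda_g(c_f)=\langle f,g\rangle^2$ for all $g\in\cS_k$, where $\langle\,,\rangle$ is the Petersson product.
\end{lem}

\begin{proof}
Let $\Pi\cong J(k,2)\times1$ be the space of level one vectors in the representation induced from $\sigma_f[2]\otimes1$ on $Q'(\mathbb A)$. The computation at the end of Proposition \ref{prop:degree} shows that $\cH^{2m+3}(\Pi)\neq0$. Choose a nonzero cocycle $c_0:\Lambda^{2m+3}\fp\to\Pi$.

The constant term along the parabolic of type $(2,2)$ embeds $\sigma_f[2]$ in $\sigma_f|\det|^{-1/2}\times\sigma_f|\det|^{1/2}$. So restricting $\varphi_Q$ to $SL(2,\RR)^2$ defines an $O(2)\times O(2)$-map $\Pi\to D_k\otimes D_k$, where $D_k$ is the space of level one forms in $\sigma_f$. Since $GL(n,\RR)=Q(\RR)O(n)$, this map does not vanish on any nonzero $O(n)$-submodule of $\Pi$. Its composite with $c_0$ is therefore nonzero on some weight vector. Applying reflections in the two copies of $O(2)$, we may assume that both weights are positive, and hence at least $k$. By Lemma \ref{lem:weight} this vector is a multiple of $\xi$. After scaling $c_0$, the vector $\varphi=c_0(\xi)$ satisfies
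\[
\varphi_Q\big(\mathrm{diag}(h_1,h_2,1)\big)=\tilde f(h_1)\tilde f(h_2).
\]

Eisenstein series $\Eis(-,w)$ induced from the discrete spectrum are holomorphic on the unitary axis \cite{La,MW2}. So $\Eis(-,0):\Pi\to\cA$ is a map of modules. Let $c_f$ be its composite with $c_0$.

For $\mathrm{Re}\,w$ large, $\Eis(\varphi,w)_Q$ is a sum of terms indexed by $Q'\backslash GL(n)/Q$, each an Eisenstein series on the Levi subgroup of $Q$ \cite[\S6]{BL}. A double coset is described by the numbers $j_1+j_2+j_3=4$ of coordinates which the three blocks of $Q$ receive from the first block of $Q'$. If $j_1=0$, the term does not depend on $h_1$. If $j_1=1$, it is an Eisenstein series in $h_1$ induced from the Borel subgroup. In both cases it is orthogonal to $\tilde g(h_1)$. The same holds for $j_2$ and $h_2$. Only the identity coset $(2,2,0)$ is left, and on $SL(2,\RR)^2$ its term is $\varphi_Q$. So the integral of $\Eis(\varphi,w)_Q$ against $\overline{\tilde g\otimes\tilde g}$ is $\langle f,g\rangle^2$. By analytic continuation this also holds at $w=0$.
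\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:detect}]
The normalized eigenforms are an orthogonal basis of $\cS_k$. By Lemmas \ref{lem:period} and \ref{lem:Eis}, no nontrivial linear combination of the classes of the $c_f$ vanishes on $R$.
\end{proof}

\section{Lifting cycles in rank four}

Let $F_4=\langle a_1,a_2,b_1,b_2\rangle$. Let $V$ be the irreducible algebraic representation of $GL(M_\QQ)$ with highest weight $(m,m,0,0)$. In this section we prove the following.

\begin{thm}\label{thm:lift}
There are a group $G$ and a homomorphism $G\to\Aut(F_4)$ such that the image of $G$ in $GL(M)$ is $P$ and $H_3(G;V)\to H_3(P;V)$ is onto.
\end{thm}

\subsection{The idea}

A class in $H_3(P;V)$ has one dimension in each of $GL(A)$, $GL(B)$ and $N$. We lift the first by replacing $GL(A)$ with a free group. We lift the second by replacing $GL(B)$ with the amalgam of the symmetry groups of two pointed graphs, the theta graph and the rose. Over each graph we replace $N$ by a product of copies of $F=\langle a_1,a_2\rangle$, one for each half-edge at the base point. These products have more homology than $N$, and the extra classes could obstruct gluing the two lifts. We show that the obstructions have degree at most $4$ in $A$, while the cycles to be lifted have degree $m+1$.

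\subsection{The amalgam}

Let $T_4\cong F^4$ be the group of automorphisms of $F_4$ which fix $F$ pointwise and have the form
\[
b_1\mapsto u_1^{-1}b_1v_1,\qquad b_2\mapsto u_2^{-1}b_2v_2\qquad(u_i,v_i\in F).
\]
It is normalized by the group $\Phi_4$ of order $8$ which permutes and inverts $b_1,b_2$.

Let $T_3\cong F^3$ be the subgroup where $v_1=v_2$, and call this common value $u_0$. Put $b_0=1$ and $b_{ij}=b_ib_j^{-1}$. Then $T_3$ acts by $b_{ij}\mapsto u_i^{-1}b_{ij}u_j$. So it is normalized by the symmetric group $\Phi_3$ which permutes the indices $0,1,2$ of the $b_{ij}$. Let $\Phi_0\subset\Phi_3\cap\Phi_4$ be generated by the exchange of $b_1$ and $b_2$. The group
\[
\Theta=\Phi_3\ast_{\Phi_0}\Phi_4
\]
maps onto $GL(B)$, since its image contains the signed permutations and the map $(b_1,b_2)\mapsto(b_1-b_2,-b_2)$.

For $s=3,4$, abelianization gives a map $T_s\to N=A\otimes B^\ast$. Each factor $F$ has image $A\otimes\beta$ for some $\beta\in B^\ast$. For $T_4$ these covectors are $b_1^\ast,b_1^\ast,b_2^\ast,b_2^\ast$. For $T_3$ they are $b_1^\ast+b_2^\ast,b_1^\ast,b_2^\ast$. In particular,
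\begin{equation}\label{eq:onto}
\text{any $s-1$ of the factors of $T_s$ together map onto $N$.}
\end{equation}

Choose a free group $L$ and a homomorphism $L\to\Aut(F)$ such that $L\to GL(A)$ is onto. Let $L$ act on $F_4$ fixing $b_1$ and $b_2$. This action normalizes $T_s$ and commutes with $\Phi_s$. So we get a homomorphism
\[
G=\big((\Phi_3\times L)\ltimes T_3\big)\ast_{(\Phi_0\times L)\ltimes T_3}\big((\Phi_4\times L)\ltimes T_4\big)\longrightarrow\Aut(F_4),
\]
and the image of $G$ in $GL(M)$ is $P$.

\subsection{Homology of the groups $T_s$}

An algebraic representation of $GL(A_\QQ)$ is graded by the action of the scalars. We call this grading the \emph{$A$-degree}. Thus $V=V_0\oplus\cdots\oplus V_{2m}$, and the Lie algebra $\fn=N_\QQ$ raises $A$-degree by one. The subspaces $V_{\geq j}$ are $P$-submodules. For these modules the homology of $N$ agrees naturally with that of $\fn$, and is computed by the Koszul complex.

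By Kostant's theorem \cite{Ko}, $H_\ast(N;V)$ is a sum of six irreducible representations of $GL(A)\times GL(B)$. There is one for each pair $x>y$ in $\{m+3,m+2,1,0\}$, and its highest weight for $GL(A)$ is $(x-1,y)$. Through degree three these weights are
\begin{equation}\label{eq:Kostant}
\begin{array}{c|c|c|c}
H_0&H_1&H_2&H_3\\ \hline
(0,0)&(m+1,0)&(m+2,0),\ (m+1,1)&(m+2,1).
\end{array}
\end{equation}
In particular $H_0(N;V)=V_0$, so $\fn V_j=V_{j+1}$ for $j\geq0$. If $\fI$ is the augmentation ideal of $\QQ[N]$, it follows that $\fI V_{\geq j}=V_{\geq j+1}$. Put $W=V_{\geq m-2}$.

\begin{lem}\label{lem:H1}
For $s=3,4$ there are $(\Phi_s\times L)$-equivariant maps
\[
\theta_s:H_1(N;V)\to H_1(T_s;W)
\]
which are right inverse to the natural maps and compatible with the inclusion $T_3\subset T_4$.
\end{lem}

\begin{proof}
Let $\Delta$ be the kernel of $T_s\to N$. There is an exact sequence
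\[
(H_1(\Delta)\otimes V_{\geq m})_N\to H_1(T_s;V_{\geq m})\to H_1(N;V_{\geq m})\to0.
\]
The subspace $\fI H_1(\Delta)$ lies in the span of the image of $[T_s,T_s]=[F,F]^s$. Each factor $[F,F]$ commutes with the other $s-1$ factors of $T_s$. By \eqref{eq:onto}, its image in $H_1(\Delta)$ is fixed by $N$. Therefore $\fI^2H_1(\Delta)=0$. Since $V_{\geq m}=\fI^2W$, the map
\[
(H_1(\Delta)\otimes V_{\geq m})_N\to(H_1(\Delta)\otimes W)_N
\]
is zero. Hence $H_1(T_s;V_{\geq m})\to H_1(T_s;W)$ factors uniquely through a map
\[
H_1(N;V_{\geq m})\to H_1(T_s;W).
\]
By uniqueness, these maps are equivariant and compatible with $T_3\subset T_4$.

By \eqref{eq:Kostant}, every class in $H_1(N;V)$ is represented by a cycle in $\fn\otimes V_m$. So $H_1(N;V_{\geq m})\to H_1(N;V)$ is a surjection of algebraic representations of $GL(A)\times GL(B)$. Choose one equivariant section and compose it with the maps above.
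\end{proof}

The next lemma removes the obstruction to gluing.

\begin{lem}\label{lem:H2}
For $s=3,4$, the map $H_2(T_s;W)_L\to H_2(T_s;V)_L$ is zero.
\end{lem}

\begin{proof}
It suffices to show that the image of $H_2(T_s;W)$ in $H_2(T_s;V)$ has no trivial composition factor as an $L$-module. Consider the spectral sequence of the filtration of $V$ by the $V_{\geq j}$. Since $T_s$ acts trivially on the quotients, its first page is $\cC=H_\ast(T_s)\otimes V$. The abelianization $T_s\to A^s$ is injective in homology, and it identifies $\cC$ with a subcomplex of the Koszul complex $\Lambda^\ast(A^s)\otimes V$. The image in question is filtered by subquotients of the part of $H_2(\cC)$ of $A$-degree at least $m$. Now $m>4$, and $SL(A)$ is Zariski dense in $SL_2$. So it is enough to show that the $SL(A)$-invariants in $H_2(\cC)$ have $A$-degree at most $4$.

For $S\subset\{1,\ldots,s\}$, let $\cC_S$ be the quotient complex of $(\Lambda^\ast A)^{\otimes s}\otimes V$ obtained by projecting the factors indexed by $S$ onto $\Lambda^2A$. Since $H_\ast(F)$ is the kernel of $\Lambda^\ast A_\QQ\to\Lambda^2A_\QQ$, we have an exact sequence of complexes
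\[
0\to\cC\to\cC_\emptyset\to\bigoplus_{|S|=1}\cC_S\to\bigoplus_{|S|=2}\cC_S\to\cdots.
\]
Hence each irreducible constituent of $H_2(\cC)$ occurs in one of the groups
\[
H_{2+|S|}(\cC_S)=(\Lambda^2A)^{\otimes|S|}\otimes H_{2-|S|}(A^{S'};V),\qquad|S|\leq2,
\]
where $S'$ is the complement of $S$.

Suppose first that $A^{S'}\to N$ is onto. Its kernel is a sum of copies of $A$, and $H_\ast(A^{S'};V)$ is the tensor product of $H_\ast(N;V)$ with the exterior algebra on this kernel. By \eqref{eq:Kostant} there are no $SL(A)$-invariants in $H_1(N;V)$, in $H_1(N;V)\otimes A$ or in $H_2(N;V)$. So all invariants come from $H_0(N;V)=V_0$, and they have $A$-degree $2|S|+(2-|S|)\leq4$.

In the remaining case $|S|=2$ by \eqref{eq:onto}, and $A^{S'}$ has image $A\otimes\beta$. After a change of basis in $B$ we may take $\beta=b_2^\ast$. The restriction of $V$ to $GL(A\oplus\ZZ b_2)$ is the sum of the irreducibles with highest weights $(m,i,0)$, $0\leq i\leq m$. The coinvariants of the $i$th summand under $A\otimes\beta$ are $\Sym^iA_\QQ$. Only $i=0$ gives an $SL(A)$-invariant, and its contribution has $A$-degree $4$.
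\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}

Let $P'=GL(A)\ltimes N$ and $Y=H_2(P';V)$. Since $m$ is odd, \eqref{eq:Kostant} shows that the central element $-1\in GL(A)$ acts as $-1$ on $H_2(N;V)$. So this module has no $GL(A)$-homology. Also $H_3(N;V)$ has no coinvariants. As $GL(A)$ is virtually free, we obtain
\[
H_3(P';V)=0,\qquad Y=H_1(GL(A);H_1(N;V)).
\]
The map $G\to P$ factors through $\overline G=\Theta\ltimes P'$. The groups $\Theta$ and $GL(B)$ are virtually free, so $H_3(\overline G;V)\to H_3(P;V)$ is the map $H_1(\Theta;Y)\to H_1(GL(B);Y)$. This is onto because $\Theta\to GL(B)$ is onto. It remains to show that $H_3(G;V)\to H_3(\overline G;V)$ is onto.

The module $H_1(N;V)$ is the tensor product of a representation of $GL(A)$ and a representation of $GL(B)$. So the surjection $H_1(L;H_1(N;V))\to Y$ has a $GL(B)$-equivariant section. Fix one. Composing it with $\theta_s$ gives a map from $Y$ to the last term of the exact sequence
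\[
0\to H_2(T_s;W)_L\to H_2(L\ltimes T_s;W)\to H_1(L;H_1(T_s;W))\to0.
\]
Lift to the middle term and then pass from $W$ to $V$. By Lemma \ref{lem:H2} the result does not depend on the lift. We get maps
\[
\psi_s:Y\to H_2(L\ltimes T_s;V).
\]
By Lemma \ref{lem:H1} and naturality, $\psi_s$ is $\Phi_s$-equivariant and right inverse to the projection to $H_2(P';V)=Y$, and the inclusion $T_3\subset T_4$ carries $\psi_3$ to $\psi_4$.

The groups $\Phi_i$ are finite. So the Mayer--Vietoris sequences of $G$ and $\overline G$ read
\begin{gather*}
H_3(G;V)\xrightarrow{\partial}H_2(L\ltimes T_3;V)_{\Phi_0}\to H_2(L\ltimes T_3;V)_{\Phi_3}\oplus H_2(L\ltimes T_4;V)_{\Phi_4},\\
0\to H_3(\overline G;V)\xrightarrow{\partial}Y_{\Phi_0}\to Y_{\Phi_3}\oplus Y_{\Phi_4},
\end{gather*}
and the first maps to the second. Let $y\in H_3(\overline G;V)$. The properties of the $\psi_s$ show that $\psi_3(\partial y)$ maps to zero in the first sequence. So it equals $\partial\tilde y$ for some $\tilde y\in H_3(G;V)$. The image of $\tilde y$ in $H_3(\overline G;V)$ has the same boundary as $y$, so it equals $y$. \qed

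\section{From rank four to rank $n$}

We pass to rank $n$ by the homomorphism
\[
\Gamma=\Aut(F_4)\ltimes(F_4\times F_4)^m\to\Aut(F_n)
\]
in which the $i$th pair $(u,v)$ acts by $x_i\mapsto u^{-1}x_iv$. This is one of the assembly maps of \cite{CHKV}. The image of $\Gamma$ in $GL(n,\ZZ)$ is $GL(M)\ltimes U$.

\begin{prop}\label{prop:kernel}
A class $c\in H^{2m+3}(GL(n,\ZZ))$ which vanishes on $\Aut(F_n)$ also vanishes on $R$.
\end{prop}

\begin{proof}
Let $\Omega$ be $GL(M)$ or $P$, and consider the spectral sequence
\[
E_2^{p,j}=H^p(\Omega;\Lambda^jU_\QQ^\ast)\Longrightarrow H^{p+j}(\Omega\ltimes U).
\]
The group $GL(X)$ acts on it by conjugation and fixes the restriction of $c$. By the Cauchy formula, $\Lambda^\ast U_\QQ^\ast$ is the sum of the products of Schur functors $S_\mu M_\QQ^\ast\otimes S_{\mu'}X_\QQ$, where $\mu'$ is the transpose of $\mu$. So $GL(X)$ acts semisimply on every page. Invariants occur only for $\mu'=\emptyset,(2^m),(4^m)$, that is, for $j=0,2m,4m$. For $j=2m$ the invariants in $\Lambda^jU_\QQ^\ast$ form a copy of $V^\ast$.

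We have $4m>2m+3$. Also $H^{2m+3}(\Omega)=0$, since $\Omega$ has virtual cohomological dimension at most $6$. So in total degree $2m+3$ the only invariants are
\[
H^3(\Omega;V^\ast)\subset E_2^{3,2m}.
\]
Thus the restriction of $c$ to $GL(M)\ltimes U$ has filtration at least $3$, and its leading term is represented by a class $\bar c\in H^3(GL(M);V^\ast)$. If $\bar c$ vanishes on $P$, then $c|_R$ is an invariant class of filtration at least $4$, and so is zero.

Now pull back to $\Gamma$, where $c$ vanishes. In the spectral sequence of $\Gamma$ the row $j=2m$ is the top row, so it receives no differentials. Hence $\bar c$ maps to zero in
\[
H^3\big(\Aut(F_4);H^{2m}(F_4^{2m})\big)=H^3\big(\Aut(F_4);(M_\QQ^\ast)^{\otimes2m}\big).
\]
The copy of $V^\ast$ has weight $(2,\ldots,2)$ for the diagonal torus of $GL(X_\QQ)$, so it lies in $(\Lambda^2M_\QQ^\ast)^{\otimes m}$. The map $H^2(M)\to H^2(F_4\times F_4)$ induced by $(u,v)\mapsto[v]-[u]$ is antisymmetrization up to sign, which is injective. Therefore $V^\ast\to(M_\QQ^\ast)^{\otimes2m}$ is an injection of algebraic representations, and it splits. It follows that $\bar c$ vanishes in $H^3(\Aut(F_4);V^\ast)$, and hence in $H^3(G;V^\ast)$. By the dual of Theorem \ref{thm:lift}, it vanishes on $P$.
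\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:stable}]
Let $n\geq3$ be arbitrary. Stable classes of positive degree vanish on $\Out(F_n)$ by the theorem recalled in Remark \ref{rem:IKW}, and so they vanish on $\Aut(F_n)$. Corollary \ref{cor:upper} therefore proves both theorems except for the two dimension counts in degree $2n-5$. It also proves these when $\cS_{n-1}=0$.

If $\cS_{n-1}\neq0$ then $n\geq13$ is odd. By Proposition \ref{prop:kernel} we have the following inclusions of subspaces of $H^{2n-5}(GL(n,\ZZ))$:
\[
\{\text{stable classes}\}\subset\ker\phi^\ast\subset\{c: c|_{\Aut(F_n)}=0\}\subset\{c:c|_R=0\}.
\]
The first has codimension at most $\dim\cS_{n-1}$ by Corollary \ref{cor:upper}. The last has codimension at least $\dim\cS_{n-1}$ by Proposition \ref{prop:detect}. So all four are equal and have this codimension.
\end{proof}

\section{Even rank}

For even $n$, Theorem \ref{thm:main} says that $\phi^\ast=0$ for $0<q<2n-4$. We include a short proof that this is sharp, and claim no novelty for it. The cycle is the abelian form of the Morita cycle \cite{CHKV}, whose nonvanishing is the theorem of \cite{KMP2}. The cocycle is a generalized modular symbol in the sense of Ash and Borel \cite{AB}; compare the product classes of Ash, Miller and Patzt \cite{AMP}.

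\begin{prop}\label{prop:even}
If $n\geq6$ is even, then $\phi^\ast\neq0$ in degree $2n-4$.
\end{prop}

\begin{proof}
Let $r=n-2$. Give $F_n$ the basis $a_1,a_2,x_1,\ldots,x_r$ and write $\ZZ^n=A\oplus X$. The automorphisms $x_i\mapsto a_1^{p_i}x_ia_2^{q_i}$ form a group which maps isomorphically to $U'=\Hom(X,A)\cong\ZZ^{2r}$. So it suffices to find a class in $H^{2r}(GL(n,\ZZ))$ which is nonzero on $U'$.

Consider the contractible space of inner products on $\RR^n$. For each splitting $\ZZ^n=M_1\oplus M_2$ with ranks $2$ and $r$, the condition $M_1\perp M_2$ defines a closed submanifold. Its normal space $(M_1\otimes M_2)_\RR^\ast$ is canonically oriented, because both ranks are even. The family of these submanifolds is locally finite, since on a compact set the corresponding projections are integer matrices of bounded norm. The sum of their Thom classes is a class in $H^{2r}(GL(n,\ZZ))$.

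Now take the inner products which make $\ZZ^n/A$ a fixed copy of the root lattice $\mathsf A_r$, and make $A$ a fixed copy of $\mathsf A_2$ scaled by $1/2$. They form a free orbit of $U'_\RR$. Suppose that one of them has $M_1\perp M_2$. Every shortest vector lies in $M_1$ or $M_2$, and $A$ is spanned by two shortest vectors which are not orthogonal. So $A$ lies in one summand. Since $\mathsf A_r$ is indecomposable and $r>2$, this forces $A=M_1$. The complements $M_2$ of $A$ form a single free $U'$-orbit, and each gives one transverse point of intersection. So the class takes the value $\pm1$ on the torus $U'_\RR/U'$.
\end{proof}

Corollary \ref{cor:first} follows from this proposition and Theorem \ref{thm:main}, since $\cS_k\neq0$ for even $k\geq16$.

We have not determined the rank of $\phi^\ast$ in degrees $2n-4$ and $2n-3$. In those degrees the estimate \eqref{eq:second bound} also admits cuspidal representations of $GL(4)$.

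\end{document}
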